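\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\hex}{\operatorname{hex}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sE}{\mathsf{E}}

\title{Optimal Mixing and Cutoff for Switch Chains}
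\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J10; Secondary 05C80, 05C81}

\begin{document}

\begin{abstract}
The switch chain samples a labelled simple graph with prescribed degrees by repeatedly rewiring two edges. Robertson recently proved that it mixes in $O(\Delta^2m\log m)$ steps when $m\ge C\Delta^8$, where $m$ is the number of edges and $\Delta$ is the maximum degree. We show that the mixing time is $\Theta(m\log m)$ as soon as $m\ge C\Delta^2$. The exponent $2$ is best possible. For $d$-regular graphs on $n$ vertices we treat every degree $1\le d\le n-2$, and find that the mixing time is $\Theta\bigl(\frac{dn^2}{n-d}\log n\bigr)$.

We also prove total variation cutoff for all regular degree sequences and for all sequences with $\Delta^2=o(m)$. When $\Delta=m^{o(1)}$, the cutoff occurs at $\frac32m\log m$. The proofs rest on the exponential decay of the Dirichlet energy of a power of the density, with exponent slightly above $1/2$.
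\end{abstract}

\maketitle

\section{Introduction}

Fix a set $V$ of $n$ vertices and a sequence $\mathbf d=(d_v)_{v\in V}$ of positive integers. A \emph{realization} of $\mathbf d$ is a simple graph on $V$ in which each $v$ has degree $d_v$, and we suppose that there is more than one. Put $m=\frac12\sum_vd_v$ and $\Delta=\max_vd_v$.

The \emph{switch chain} $\bS$ is the standard Markov chain for sampling a uniform realization. Each step is idle with probability $1/2$. A step which is not idle draws a uniform pair of vertex-disjoint edges and a uniform one of the three perfect matchings on their endpoints. The matching is substituted for the pair if the resulting graph is simple. By the Havel--Hakimi argument such moves connect any two graphs with the same degrees, so the chain converges to the uniform law. We write $\tmix(\bS,\varepsilon)$ for the least number of steps after which the total variation distance from this law is at most $\varepsilon$ for every initial state, and $\tmix(\bS)=\tmix(\bS,1/4)$.

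Following work of Kannan, Tetali, and Vempala~\cite{KTV}, Cooper, Dyer, and Greenhill~\cite{CDG} proved polynomial mixing for regular graphs, and conjectured the bound $O(n\log n)$ for each fixed degree. Greenhill and Sfragara~\cite{GS} obtained polynomial mixing for irregular sequences with $3\le\Delta\le\sqrt{2m}/3$. Tikhomirov and Youssef~\cite{TY1,TY2} proved the bipartite analogue of the conjecture. The conjecture itself was settled by Robertson~\cite{Rob}, who used high-dimensional expansion to show that
\[
\tmix(\bS)\le C\Delta^2m\log m\qquad\text{whenever }m\ge C\Delta^8 .
\]
Our first result removes the factor $\Delta^2$ and reaches the range of Greenhill and Sfragara up to a constant factor.

\begin{theorem}\label{thm:main}
For some absolute constant $C$, every degree sequence with $m\ge C\Delta^2$ satisfies
\[
C^{-1}m\log m\le\tmix(\bS)\le Cm\log m,
\]
and the spectral gap of $\bS$ lies between $1/(Cm)$ and $C/m$.
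\end{theorem}

For regular graphs, Robertson's theorem covers $d\lesssim n^{1/7}$. We need no restriction on the degree.

\begin{theorem}\label{thm:regular}
For some absolute constant $C$ and all $1\le d\le n-2$ with $dn$ even, the switch chain on $d$-regular graphs with $n$ vertices satisfies
\[
C^{-1}\frac{dn^2}{n-d}\log n\le\tmix(\bS)\le C\frac{dn^2}{n-d}\log n .
\]
In particular $\tmix(\bS)=\Theta(dn\log n)$, uniformly over $1\le d\le n/2$.
\end{theorem}

When $d=n-2$ we have $m\ge\Delta^2/2$, while the mixing time has order $m^{3/2}\log m$. Thus only the constant can be improved in the hypothesis $m\ge C\Delta^2$ of Theorem~\ref{thm:main}.

We next show that the convergence is abrupt, and locate it when the degrees are subpolynomial.

\begin{theorem}[Cutoff]\label{thm:cutoff}
Consider degree sequences with $n\to\infty$ which either satisfy $\Delta^2=o(m)$ or are regular, of arbitrary degrees $1\le d\le n-2$. Then $\tmix(\bS,\varepsilon)/\tmix(\bS)\to1$ for every $\varepsilon\in(0,1)$.
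\end{theorem}

\begin{theorem}\label{thm:location}
Under the hypothesis of Theorem~\ref{thm:main}, for every $\varepsilon\in(0,1)$,
\[
\tmix(\bS,\varepsilon)=\tfrac32m\log m+O_\varepsilon\bigl(m\log\Delta+m\log\log m\bigr).
\]
\end{theorem}

For fixed $d$, the mixing time in the conjecture of Cooper, Dyer, and Greenhill is therefore $(\frac34+o(1))\,dn\log n$. The proofs of all four theorems are completed in Section~\ref{sec:discrete}.

We work in continuous time and follow the Dirichlet energy of $f=\rho^{r/2}$, where $\rho$ is the density of the chain and $r$ is slightly larger than $1$. The derivative of this energy is a sum over pairs of switches. When $m\ge C\Delta^2$, almost every interacting pair lies in a copy of the Cayley graph of $\mathfrak S_3$. Such a copy dissipates a fixed fraction of its energy, up to an error given by the signed sum of $f$ over the copy. An identity in $\mathfrak S_4$ expresses this signed sum through second differences along commuting switches. The commuting pairs contribute $r-1$ times the squares of these second differences, and $r-1\asymp1/m$ is enough to absorb the error. For this choice of $r$ the initial energy is polynomial in $m$, so exponential decay gives the optimal mixing time. Dense regular graphs require $r-1\asymp1/n$, together with a separate argument which first brings the relative entropy down to $O(n\log n)$.

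Differentiating an energy along the semigroup is the method of Bakry and \'Emery~\cite{BE}. Discrete versions were developed in~\cite{BCDP,CDP}, and for power entropies in~\cite{JY}. Reduction to three-particle blocks is familiar for random transpositions and related processes~\cite{Cap,EMT,Ric}. Our deduction of cutoff from curvature adapts the argument of Salez~\cite{Sal} and of Pedrotti and Salez~\cite{PS}. The upper bound in Theorem~\ref{thm:location} uses Robertson's idea of comparing with the unrestricted walk on pairings.

Two questions remain open here. We do not identify the leading constant of the cutoff time when $\Delta$ grows like a power of $m$. We also do not treat irregular sequences with $\Delta\gg\sqrt m$.

Among related results, polynomial mixing is known for $P$-stable families~\cite{EGM} and for all bipartite degree sequences~\cite{FQW}. A preprint of OpenAI~\cite{OAI} announces the bound $2n^8$ for all degree sequences, for a chain which proposes switches on four uniform vertices. Cutoff was known for rewiring walks on perfect matchings~\cite{DH,OT}, which include the case $d=1$. Kortchemski, Bu\v si\'c, and Massouli\'e~\cite{KBM} recently proved it for the macroscopic projection of a type-constrained switch chain on bipartite matchings.

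Section~\ref{sec:background} sets up notation. Sections~\ref{sec:sparse} and~\ref{sec:dense} prove energy decay for sparse sequences and for dense regular sequences. Section~\ref{sec:mixing} turns this decay into mixing bounds, Section~\ref{sec:cutoff} proves the lower bounds and cutoff, and Section~\ref{sec:discrete} returns to discrete time.

\section{Background and notation}\label{sec:background}

Let $\Omega$ be the set of realizations and $\pi$ the uniform law on it. Counting pairings of half-edges gives $|\Omega|\le(2m)^m$. Unless we say otherwise, $\E$ denotes expectation under $\pi$. The mean of $g$ under another law $\nu$ is $\nu(g)$. For a pair $e$ of vertices, $x_e$ is the indicator that $e$ is an edge.

A \emph{switch} at $G\in\Omega$ is a $4$-cycle $a$ in the complete graph on $V$ whose four \emph{sides} are alternately edges and non-edges of $G$. Let $\cA(G)$ be the set of switches at $G$, so that $|\cA(G)|\le m^2$. Put $G^a=G\triangle a$ and $\nabla_af(G)=f(G^a)-f(G)$. We call the unordered pair $\{G,G^a\}$ a \emph{transition}. With $q=1/(2m)$, define
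\[
\bL f=q\sum_{a}\nabla_af,\qquad \Gamma f=\frac q2\sum_a(\nabla_af)^2,\qquad \cE(f)=\E\,\Gamma f=-\E(f\bL f),
\]
where the sums are over $\cA(G)$. Every realization has $N=\binom m2-\sum_v\binom{d_v}2$ pairs of disjoint edges, and $\bS(G,G^a)=1/(6N)$. Hence
\begin{equation}\label{eq:tau}
\bS=\bI+\bL/\tau,\qquad \tau=3N/m=\tfrac32m+O(\Delta).
\end{equation}

Let $P_t=e^{t\bL}$. For an initial law $\nu_0$ we write $\nu_t=\nu_0P_t$ and $\rho_t=\nu_t/\pi$. Then $\partial_t\rho_t=\bL\rho_t$, and $\rho_t>0$ for $t>0$. Let $\tv(t)$ be the maximum of $\|\nu_t-\pi\|_{\mathrm{TV}}$ over all $\nu_0$, let $t_{\bL}(\varepsilon)$ be the first time at which $\tv(t)\le\varepsilon$, and let $\gamma$ be the spectral gap of $\bL$. We use the standard inequality $e^{-\gamma t}\le2\tv(t)$; see~\cite{LP}.

Put $\delta=\Delta^2/m$. We work in two regimes.
\begin{itemize}
\item In the \emph{sparse regime}, $\delta\le\delta_0$ for a sufficiently small absolute constant $\delta_0$.
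\item In the \emph{dense regime}, $\mathbf d$ is $d$-regular and $p=d/n$ lies in $[p_0,1/2]$, for an arbitrary fixed $p_0>0$. Here $\delta=2p\le1$ and $q=1/(pn^2)$.
\end{itemize}
The positive constants $c,C$ may change from line to line. They and all implied constants are absolute in the sparse regime, and depend only on $p_0$ in the dense regime. Any further dependence is shown by a subscript. We always take $m$ large in terms of the fixed parameters.

Two switches \emph{overlap} if they have a common side; in particular a switch overlaps itself. If $a,b\in\cA(G)$ do not overlap, they can be performed in either order, and we have the \emph{second difference}
\[
\nabla_a\nabla_bf(G)=f(G^{ab})-f(G^a)-f(G^b)+f(G).
\]
Sums over pairs of switches are always over ordered pairs. We set
\[
\cH(f)=q^2\,\E\sum_{a,b\text{ not overlapping}}(\nabla_a\nabla_bf)^2 .
\]

Suppose that $X,Y\subseteq V$ are disjoint $k$-sets and that the edges of $G$ between them form a perfect matching. Replacing this matching by an arbitrary one gives $k!$ realizations, which form a \emph{$k$-cell of edge type}. Cells of \emph{non-edge type} are defined in the same way using non-edges. A $k$-cell is a copy of $\mathfrak S_k$ in which the transpositions are switches. In particular a $3$-cell, with its nine transitions, is a copy of $K_{3,3}$. An \emph{extension} of a $3$-cell is a $4$-cell containing it, obtained by adding one vertex to each of $X$ and $Y$.

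Given $G$ and a pair $e=uv$, let $\chi_e(y,z)=1$ if $y\ne z$ and exactly one of $e$ and $yz$ is an edge, and let $\chi_e(y,z)=0$ otherwise. The switches with side $e$ are the cycles $uvzw$ with
\begin{equation}\label{eq:index}
\chi_e(v,z)=\chi_e(u,w)=1,\qquad z\ne w,\qquad\chi_e(z,w)=0 .
\end{equation}
Two switches $uvzw$ and $uvz'w'$ form a \emph{clean pair} if the six vertices are distinct and $\chi_e(z,w')=\chi_e(z',w)=1$. Equivalently, they lead from $G$ to two different neighbors in a common $3$-cell. This cell is unique, with $X=\{u,z,z'\}$ and $Y=\{v,w,w'\}$, and we give the pair the type of its cell.

\begin{lemma}\label{lem:count}
The following hold for every degree sequence and every $G\in\Omega$.
\begin{enumerate}
\item[(i)] An edge is a side of between $2m-O(\Delta^2)$ and $2m$ switches. A non-edge is a side of at most $\Delta^2$ switches.
\item[(ii)] A switch forms a clean pair of edge type with $4m-O(\Delta^2)$ switches, and overlaps $O(\Delta^2)$ others.
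\item[(iii)] A $3$-cell of edge type has at least $2m-O(\Delta^2)$ extensions.
\end{enumerate}
\end{lemma}

\begin{proof}
A switch through a non-edge $uv$ is determined by a neighbor of $u$ and a neighbor of $v$. A switch through an edge $uv$ is determined by one of the $2m$ oriented edges $(z,w)$. Only $O(\Delta^2)$ oriented edges have an endpoint in, or adjacent to, a given set of at most six vertices. Each of the others can serve as $(z,w)$ in (i), as $(z',w')$ in (ii), or as the added pair in (iii).
\end{proof}

\section{Energy decay for sparse degree sequences}\label{sec:sparse}

The goal of this section is the following theorem. The lemmas leading to it hold for all degree sequences and will be used again in Section~\ref{sec:dense}.

\begin{theorem}\label{thm:sparse}
In the sparse regime there is an absolute constant $\kappa$ such that, with $r=1+\kappa/m$ and $f_t=\rho_t^{r/2}$, every initial law satisfies
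\[
\frac{d}{dt}\cE(f_t)\le-c\,\cE(f_t)\qquad(t>0).
\]
\end{theorem}

Let $1<r\le4/3$, $s=2/r\in[3/2,2)$, and $f=\rho_t^{r/2}$, so that $\rho_t=f^s$. For positive $x,y,z$ put
\[
T(x;y,z)=(y-x)\frac{z^s-x^s}{sx^{s-1}}+(z-x)\frac{y^s-x^s}{sx^{s-1}} .
\]
At a realization $G$, write
\[
U_a=\nabla_af(G),\qquad W_a=\frac{f(G^a)^s-f(G)^s}{sf(G)^{s-1}},\qquad T_{ab}=U_aW_b+U_bW_a .
\]
Thus $T_{ab}=T(f(G);f(G^a),f(G^b))$. Since $\bL f=q\sum_aU_a$ and $\partial_tf=q\sum_bW_b$,
\begin{equation}\label{eq:derivative}
-\frac d{dt}\cE(f)=2\,\E(\bL f\cdot\partial_tf)=q^2\,\E\sum_{a,b}T_{ab}.
\end{equation}

\begin{lemma}\label{lem:square}
For positive $x_1,\dots,x_4$, let $B=\sum_{i=1}^4T(x_i;x_{i-1},x_{i+1})$, with indices modulo $4$.
\begin{enumerate}
\item[(i)] $T_{ab}\ge0$ if $U_aU_b\ge0$, and $T_{ab}\ge-\frac32(U_a^2+U_b^2)$ always.
\item[(ii)] $B\ge3(r-1)(x_1-x_2+x_3-x_4)^2$.
\item[(iii)] If $x_1\ge x_2$ and $x_3\ge x_4$, then $B\ge\frac12(x_1-x_2)^2$.
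\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $U_a$ and $W_a$ have the same sign. If $U_a<0<U_b$, then $|W_a|\le|U_a|\le f(G)$ and $W_b\le U_b+U_b^2/(2f(G))$. Hence $T_{ab}\ge-2|U_a|U_b-U_b^2/2$, which proves (i).

For the other two parts let $\Phi(y,z)=(y^{r/2}-z^{r/2})^2$. Suppose that $(y,z)$ moves with constant velocity, and put $Y=y^{r/2}$, $Z=z^{r/2}$, $\xi=\dot y/y$, and $\zeta=\dot z/z$. Direct differentiation gives
\begin{equation}\label{eq:hessian}
\ddot\Phi=r(r-1)(Y\xi-Z\zeta)^2+r\Bigl(1-\frac r2\Bigr)YZ(\xi-\zeta)^2\ge\frac{4(r-1)}r(\dot Y-\dot Z)^2 .
\end{equation}
In particular $\Phi$ is convex. Let $P=(x_1^s,x_2^s)$, $P'=(x_4^s,x_3^s)$, and
\[
\beta=(\nabla\Phi(P)-\nabla\Phi(P'))\cdot(P-P').
\]
Define $\beta'$ in the same way with $x_2$ and $x_4$ exchanged. We have
\[
\partial_1\Phi(P)\,(x_1^s-x_4^s)=2(x_2-x_1)\frac{x_4^s-x_1^s}{sx_1^{s-1}},
\]
and this identity and its seven analogues show that $B=(\beta+\beta')/2$. Integrate~\eqref{eq:hessian} along the segment from $P'$ to $P$ and apply the Cauchy--Schwarz inequality. This gives $\beta\ge3(r-1)(x_1-x_2+x_3-x_4)^2$. The same bound holds for $\beta'$, and (ii) follows.

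Since $\Phi$ is convex and homogeneous of degree $r$,
\[
\beta\ge\Phi(P)-\Phi(P')-\nabla\Phi(P')\cdot(P-P')=\Phi(P)+(r-1)\Phi(P')-\nabla\Phi(P')\cdot P .
\]
Under the hypothesis of (iii),
\[
\nabla\Phi(P')\cdot P=r(x_4-x_3)(x_1^sx_4^{1-s}-x_2^sx_3^{1-s})\le0 .
\]
Hence $\beta\ge(x_1-x_2)^2$. As $\beta'\ge0$, this proves (iii).
\end{proof}

Averaging over the four corners of each square $G,G^a,G^{ab},G^b$ and using (ii), we obtain
\begin{equation}\label{eq:commuting}
q^2\,\E\sum_{a,b\text{ not overlapping}}T_{ab}\ge\tfrac34(r-1)\cH(f).
\end{equation}

Now let $\cC$ be a $3$-cell. Let $\sT(\cC)$ be the sum of $T_{ab}$ over all $G\in\cC$ and all clean pairs at $G$ which belong to $\cC$. Let $\sE(\cC)$ be the sum of the squared increments of $f$ over its nine transitions. Let $\sigma(\cC)$ be the difference between the sums of $f$ over the two parts of $K_{3,3}$; its sign will not matter.

\begin{lemma}\label{lem:cell}
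Every $3$-cell satisfies $\sE(\cC)\le144\,\sT(\cC)+18\,\sigma(\cC)^2$.
\end{lemma}

\begin{proof}
Let the values of $f$ on the two parts be $y_1\ge y_2\ge y_3$ and $z_1\ge z_2\ge z_3$, named so that $y_2\ge z_2$. Put $g=y_1-z_3\ge0$ and $\sigma=\sum y_i-\sum z_i$. Each path of length two in $K_{3,3}$ lies in two $4$-cycles, so $\sT(\cC)$ is the sum of $B$ over the nine $4$-cycles. All nine terms are nonnegative. Lemma~\ref{lem:square}(iii), applied to $(y_1,z_3,y_2,z_2)$, therefore gives $\sT(\cC)\ge g^2/2$. On the other hand
\[
z_1-y_3=(y_1-z_3)+(y_2-z_2)-\sigma\le2g+|\sigma| .
\]
Hence $|y_i-z_j|\le2g+|\sigma|$ for all $i,j$, and $\sE(\cC)\le72g^2+18\sigma^2$.
\end{proof}

\begin{lemma}\label{lem:sign}
If every member of a family of $3$-cells has at least $K$ extensions, then the sum over this family satisfies
\[
\frac{q^2}{|\Omega|}\sum_{\cC}\sigma(\cC)^2\le\frac CK\,\cH(f).
\]
\end{lemma}

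\begin{proof}
Identify an extension of $\cC$ with $\mathfrak S_4$ so that $\cC=\{\varphi:\varphi(4)=4\}$. Put $\sigma_i=\sum_{\varphi(i)=4}\operatorname{sgn}(\varphi)f(\varphi)$, so that $\sigma(\cC)=\pm\sigma_4$. If $\{i,j,k,l\}=\{1,2,3,4\}$, the permutations with $4\in\{\varphi(i),\varphi(j)\}$ form three cosets of the group generated by $(i\,j)$ and $(k\,l)$. Up to sign, the signed sum of $f$ over such a coset is a second difference along two vertex-disjoint switches. The identity
\[
2\sigma_4=(\sigma_4+\sigma_1)+(\sigma_4+\sigma_2)-(\sigma_1+\sigma_2)
\]
therefore bounds $\sigma(\cC)^2$ by a constant times the sum of the squares of these second differences in the $4$-cell. Now sum over all cells in the family and all their extensions. A $4$-cell extends sixteen $3$-cells, and a realization together with two vertex-disjoint switches belongs to boundedly many $4$-cells.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
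We split the sum in~\eqref{eq:derivative} into three parts. The pairs which do not overlap are handled by~\eqref{eq:commuting}.

By Lemma~\ref{lem:count}, each transition lies in at least $m$ of the $3$-cells of edge type, and each such cell has at least $m$ extensions. Also, $\cE(f)$ is $q/|\Omega|$ times the sum of the squared increments of $f$ over all transitions. By Lemmas~\ref{lem:cell} and~\ref{lem:sign}, the clean pairs of edge type therefore contribute at least $\cE(f)/288-C\cH(f)/m$.

The remaining pairs contribute at least $-C\delta\,\cE(f)$, by Lemmas~\ref{lem:count}(ii) and~\ref{lem:square}(i). Altogether,
\[
-\frac d{dt}\cE(f)\ge\Bigl(\frac1{288}-C\delta\Bigr)\cE(f)+\Bigl(\frac34\kappa-C\Bigr)\frac{\cH(f)}m .
\]
It suffices to take $\kappa$ large and $\delta_0$ small.
\end{proof}

\section{Energy decay for dense regular graphs}\label{sec:dense}

Throughout this section we are in the dense regime. A positive fraction of the overlapping pairs now fail to be clean, and they cannot be treated as an error. We prove the following substitute for Theorem~\ref{thm:sparse}.

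\begin{theorem}\label{thm:dense}
There are constants $\kappa,t_1$ such that, with $r=1+\kappa/n$ and $f_t=\rho_t^{r/2}$, every initial law satisfies
\[
\frac d{dt}\cE(f_t)\le-c\,\cE(f_t)+e^{-cn}\qquad(t\ge t_1).
\]
\end{theorem}

We first show that the graph soon becomes quasirandom. The clean pairs are then a representative sample of all overlapping pairs.

Let $\mathbf A$ be the adjacency matrix of $G$, let $\bJ$ be the all-ones matrix, and let $\Lambda=\|\mathbf A-p\bJ\|$ in operator norm. For $S\subseteq V$ put $Y_S=\sum_{z\in V}\prod_{u\in S}(\mathbf A_{uz}-p)$. We call $G$ \emph{$\alpha$-uniform} if $\Lambda\le\alpha n$ and $|Y_S|\le\alpha n$ whenever $|S|\in\{2,3\}$.

Let $\theta_e=1-p$ if $e$ is an edge and $\theta_e=p$ otherwise. Let $N_e$ be the number of switches with side $e$. By~\eqref{eq:index}, every $G\in\Omega$ satisfies
\begin{equation}\label{eq:quasi}
\|\chi_e-\theta_e\bJ\|\le\Lambda+1,\qquad N_e=\theta_e^2(1-\theta_e)n^2+O((\Lambda+1)n).
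\end{equation}
Expanding a product shows that an $\alpha$-uniform graph also has the following property.
\begin{enumerate}
\item[(U1)] If $|S|\le3$, the number of vertices whose neighborhood in $S$ is a prescribed $j$-subset is $p^j(1-p)^{|S|-j}n+O(\alpha n)$.
\end{enumerate}
To enlarge a switch to a $3$-cell, or a $3$-cell to a $4$-cell, one chooses two vertices from sets which have size at least $cn$ by (U1). The only further requirement is that they form an edge, or a non-edge, according to the type. So for small $\alpha$ the first bound in~\eqref{eq:quasi} gives a second property.
\begin{enumerate}
\item[(U2)] Each transition from $G$ lies in at least $cn^2$ of the $3$-cells, and each $3$-cell containing $G$ has at least $cn^2$ extensions.
\end{enumerate}

Our first lemma is a logarithmic Sobolev inequality with an additive defect. It is proved by sequential exposure, in the spirit of Lu and Yau~\cite{LY}.

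\begin{lemma}\label{lem:lsi}
If $g\ge0$ and $\E g^2=1$, then $\E(g^2\log g^2)\le C\cE(g)+Cn\log n$. Moreover, $\pi(\Lambda\ge\alpha n)\le\exp(Cn\log n-c\alpha^2n^2)$ for every $\alpha>0$.
\end{lemma}

\begin{proof}
Let $\nu=g^2\pi$ and let $\mu$ be the law of the binomial random graph $G(n,p)$. Since $\pi=\mu(\,\cdot\mid\Omega)$, the relative entropy of $\nu$ with respect to $\mu$ is
\[
K=\E(g^2\log g^2)+\log(1/\mu(\Omega)).
\]
Hoeffding's inequality and a union bound over a net of the sphere give the standard estimate $\mu(e^{c\Lambda^2})\le e^{Cn}$. The variational formula for entropy then gives $\nu(\Lambda^2)\le C(K+n)$. We will prove that $K\le C\cE(g)+Cn\log n$. This implies the first assertion. The case $g=1$ gives $\mu(\Omega)\ge e^{-Cn\log n}$, which implies the second.

Draw $G$ from $\nu$, and independently number the vertices $1,\dots,n$ uniformly at random. In the rest of this proof, probabilities, expectations, and $L^2$ norms refer to this experiment. For $i<j$, let $\cF_{ij}$ be generated by the numbering and the edge indicators which precede $x_{ij}$ in lexicographic order. The chain rule for relative entropy gives
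\begin{equation}\label{eq:chain}
K\le\frac1{p(1-p)}\sum_{i<j}\|\E(x_{ij}\mid\cF_{ij})-p\|_2^2 .
\end{equation}

Fix $i<j<l$ and a constant $0<\beta\le p_0/4$. Let $Z=\{i,\dots,n\}\setminus\{j,l\}$, $k=|Z|$, and $\xi_z=x_{zj}-x_{zl}$. Put $D=\sum_{z\in Z}\xi_z$, $R=\sum_{z\in Z}|\xi_z|$, and $R'=\max(R,\beta k)$. Then
\begin{equation}\label{eq:three}
\xi_i=\frac2{R'}\sum_{z\in Z}\xi_i\one_{\{\xi_i\xi_z=-1\}}+\frac{|\xi_i|D}{R'}+\xi_i\Bigl(1-\frac R{R'}\Bigr).
\end{equation}
We estimate the three terms in turn.

The cycle $a_z=ijzl$ is a switch exactly when $\xi_i\xi_z=-1$. This switch reverses the sign of $\xi_i$, and preserves $R'$ and the atoms of $\cF_{ij}$. Fix the numbering and an atom $F\subseteq\Omega$. The integral of the first term over $F$ is
\[
\sum_{G\in F}\sum_z\frac{\xi_i}{R'}\bigl(\nu(G)-\nu(G^{a_z})\bigr),
\]
where $z$ ranges over the at most $R'$ indices which give a switch. Factor the difference of squares and apply the Cauchy--Schwarz inequality. The square of this integral is then at most
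\[
\frac{4\nu(F)}{\beta k}\sum_{G\in F}\pi(G)\sum_z(\nabla_{a_z}g)^2 .
\]
Divide by $\nu(F)$, sum over the atoms, and average over the numbering. Each $a_z$ with $z\ne i$ is a uniform $4$-cycle, so the conditional expectation of the first term has squared norm at most $C\cE(g)/(\beta n^2)$.

Condition on $G$ and on the vertices numbered $j$ and $l$. Then $Z$ is a uniform $k$-subset of the other vertices, and the vertex numbered $i$ is uniform in $Z$. By regularity $\sum_{z\ne j,l}\xi_z=0$, so $\E D^2\le k$. The second term therefore has squared norm at most $1/(\beta^2k)$.

The squared norm of the third term is at most $\E\bigl(\frac Rk\one_{\{R<\beta k\}}\bigr)\le\beta\,\Prob(R<\beta k)$. The codegree of $j$ and $l$ is $p^2n+Y_{\{j,l\}}$. If $|Y_{\{j,l\}}|\le pn/5$, it follows that $\sum_{z\ne j,l}|\xi_z|\ge pn/2$, and Chebyshev's inequality bounds the conditional probability of $R<\beta k$ by $C/k$. Also $\sum_{u\ne v}Y_{\{u,v\}}^2\le\operatorname{tr}(\mathbf A-p\bJ)^4\le\Lambda^2n^2$, so the fraction of pairs with $|Y_{\{u,v\}}|>pn/5$ is at most $C\Lambda^2/n^2$.

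Inserting these estimates in~\eqref{eq:three} gives
\[
\|\E(x_{ij}-x_{il}\mid\cF_{ij})\|_2^2\le C\Bigl(\frac{\cE(g)}{\beta n^2}+\frac1{\beta^2(n-i)}+\frac{\beta(K+n)}{n^2}\Bigr).
\]
This is also true for $l=j$. The average of $x_{il}$ over $j\le l\le n$ is a hypergeometric proportion, and its squared $L^2$ distance from $p$ is at most $C/(n-j+1)$. Averaging over $l$ and substituting in~\eqref{eq:chain}, we get
\[
K\le C\bigl(\beta^{-1}\cE(g)+\beta^{-2}n+\beta(K+n)+n\log n\bigr).
\]
Here $C$ does not depend on $\beta$, so a small choice of $\beta$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:burn}
The following hold for every initial law.
\begin{enumerate}
\item[(i)] $\log\E\rho_t^2\le n^2e^{-ct}+Cn\log n$.
\item[(ii)] For fixed $\alpha\in(0,1)$ and all $t\ge C_\alpha$, we have $\nu_t(G\text{ is not $\alpha$-uniform})\le e^{-c_\alpha n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
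Let $y(t)=\log\E\rho_t^2$ and $g=e^{-y/2}\rho_t$. Then $y'=-2\cE(g)$, and Jensen's inequality gives $\E(g^2\log g^2)\ge-2\log\E g=y$. By Lemma~\ref{lem:lsi}, $y'\le-c(y-Cn\log n)$. Since $y(0)\le\log|\Omega|\le n^2$, this proves (i).

Let $\beta\in(0,1)$ be fixed. By (i), the tail bound in Lemma~\ref{lem:lsi}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Lambda}
\nu_t(\Lambda>\beta n)\le e^{-c\beta^2n^2}\qquad(t\ge C_\beta).
\end{equation}
By~\eqref{eq:quasi}, $\bL x_e=-(1-p)(x_e-p)+O((\Lambda+1)/n)$. Let $|S|\in\{2,3\}$. The switches containing two vertices of $S$ have total rate $O(1)$. Every other switch changes at most one factor in each product defining $Y_S$. Hence
\[
\bL Y_S=-|S|(1-p)Y_S+O(\Lambda+1).
\]
Furthermore, $Y_S$ makes bounded jumps at total rate $O(n)$. So $F=\exp(\pm\beta Y_S)$ satisfies
\[
\bL F\le\beta F\bigl(\mp|S|(1-p)Y_S+C(\Lambda+1)+C\beta n\bigr).
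\]
Take $\beta$ to be a small multiple of $\alpha$, and note that $|S|(1-p)\ge1$. Separating the cases $\pm Y_S\ge\alpha n/2$ and $\pm Y_S<\alpha n/2$, we obtain
\[
\bL F\le-\tfrac14\alpha\beta nF+Cn\bigl(e^{\alpha\beta n/2}+e^{\beta n}\one_{\{\Lambda>\beta n\}}\bigr).
\]
Since $F\le e^{\beta n}$, this and~\eqref{eq:Lambda} give $\nu_t(F)\le C_\alpha e^{\alpha\beta n/2}$ for $t\ge C_\beta+4/\alpha$. Markov's inequality and a union bound over $S$ prove (ii).
\end{proof}

Quasirandomness will control the terms $T_{ab}$ only when $W_a$ and $W_b$ are comparable to $U_a$ and $U_b$. The next lemma deals with the switches for which this fails.

Fix a small $\alpha$, call $G$ \emph{good} if it is $\alpha$-uniform, and let $\mathcal B$ be the set of realizations which are not $\alpha/2$-uniform. Put $\cR=n^2\,\E(f^2\one_{\mathcal B})$. If $G$ is not good, then $G$ and all its neighbors lie in $\mathcal B$. Therefore
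\begin{equation}\label{eq:bad}
q\,\E\Bigl(\one_{\{G\text{ not good}\}}\sum_aU_a^2\Bigr)\le C\cR .
\end{equation}
For $M>1$, a switch $b$ at $G$ is \emph{$M$-steep} if $f(G^b)>Mf(G)$. It is \emph{supported} if $G$ is good and, for some side $e$ of $b$, at least half of the switches $a$ through $e$ satisfy $U_a\ge U_b/20$. Let
\[
\cE_M=q\,\E\sum_{b\ M\text{-steep}}U_b^2\le\cE(f),
\]
and let $\cE_M^*$ be the same sum restricted to supported switches.

\begin{lemma}\label{lem:steep}
If $M\ge12$, then $\cE_M\le\cE_M^*+C\cH(f)/n+C\cR$, with $C$ independent of $M$ and $\alpha$.
\end{lemma}

\begin{proof}
Let $b=v_1v_2v_3v_4$ be $M$-steep and unsupported at a good $G$. A \emph{detour} is a list of twelve distinct vertices $z_i,w_i,y_i$ outside $b$, with $i$ taken modulo $4$, such that
\begin{itemize}
\item $a_i=v_iv_{i+1}z_iw_i$ is a switch at $G$ with $U_{a_i}<U_b/20$, and
\item $c_i=v_iw_iy_iz_{i-1}$ is a switch at $G$.
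\end{itemize}
There are at least $cn^2$ choices for each $a_i$. Exactly one of $v_iw_i$ and $v_iz_{i-1}$ is an edge, so (U1) leaves at least $cn$ choices for each $y_i$. Hence there are at least $cn^{24}$ pairs of disjoint detours.

Given a detour, let $G_1=G\triangle a_1\triangle\cdots\triangle a_4$. Performing $c_1,\dots,c_4$ on $G^b$ gives a realization which differs from $G_1$ only on pairs inside the detour. The two induced graphs on the detour have the same degrees, so boundedly many switches inside the detour join them. We obtain a path of bounded length from $G^b$ to $G_1$ in which each switch uses at most one vertex of $b$.

A second, disjoint detour gives switches $a_i'$ and a path from $G^b$ to $G_1'$. A switch of one path shares at most one vertex with a switch of the other, so they do not overlap. The two paths thus span a grid of realizations with corners $G^b,G_1,G_1',G_2$. Each of
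\[
f(G_2)-f(G_1)-f(G_1')+f(G^b),\quad f(G_1)-f(G)-\sum_iU_{a_i},\quad f(G_1')-f(G)-\sum_iU_{a_i'}
\]
is a sum of boundedly many second differences, along pairs of switches with at most one common vertex. Since $f(G)\le U_b/10$, the three expressions add up to
\[
f(G_2)+U_b-f(G)-\sum_i(U_{a_i}+U_{a_i'})\ge U_b/2 .
\]
So one of these second differences satisfies $|\nabla_a\nabla_{a'}f(G')|\ge cU_b$.

Here $a$ and $a'$ cover at least seven of the $28$ vertices in use, and $G'$ differs from $G$ only on pairs of those $28$ vertices. A given triple $(G',a,a')$ therefore arises from $O(n^{21})$ choices of $G$, $b$, and the two detours. It follows that the unsupported switches at good graphs contribute at most $Cqn^{-3}\cdot q^{-2}\cH(f)\le C\cH(f)/n$ to $\cE_M$. The graphs which are not good are covered by~\eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $M\ge12$. Until the parameters are chosen, the constants $c,C$ do not depend on $M$, $\alpha$, or $\kappa$. Write the contribution of the overlapping pairs to~\eqref{eq:derivative} as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ contains the pairs in which neither switch is $M$-steep.

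We begin with $\Sigma_1$. If $a$ is not $M$-steep, then $|W_a|\le M|U_a|$. Fix a good $G$ and a pair $e=uv$. Regard $U$ and $W$ as vectors indexed by $(z,w)\in V^2$, equal to zero unless $uvzw$ is a switch which is not $M$-steep. By~\eqref{eq:quasi}, $\|\chi_e\otimes\chi_e-\theta_e^2\,\bJ\otimes\bJ\|\le C\alpha n^2$. Consequently
\[
\sum U_{zw}W_{z'w'}=\theta_e^{-2}\sum U_{zw}W_{z'w'}\,\chi_e(z,w')\chi_e(z',w)+O(M\alpha n^2)\sum U_{zw}^2 .
\]
Each switch shares three or more vertices with only $O(n)$ switches, so such pairs can be absorbed in the error term. What remains on the right is a sum over clean pairs. Summing over $e$ and $G$, and using~\eqref{eq:bad} when $G$ is not good, we find
\begin{equation}\label{eq:sigma1}
\Sigma_1\ge\frac{q^2}{|\Omega|}\sum_{\cC}\theta_{\cC}^{-2}\,\sT^\circ(\cC)-CM\alpha\,\cE(f)-CM\cR .
\end{equation}
The sum is over $3$-cells of both types, and $\theta_{\cC}$ is $1-p$ or $p$ according to the type. The quantity $\sT^\circ(\cC)$ is $\sT(\cC)$ without the terms which involve an $M$-steep switch.

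Let $\sE'(\cC)$ be the part of $\sE(\cC)$ coming from $(M/6)$-steep switches. We claim that
\begin{equation}\label{eq:truncated}
\sT^\circ(\cC)\ge\sE(\cC)/144-C\sigma(\cC)^2-C\sE'(\cC).
\end{equation}
If $\cC$ has no $M$-steep switch, this follows from Lemma~\ref{lem:cell}. Otherwise scale $f$ so that its maximum on $\cC$ is $1$. Then $\sE(\cC)\le9$, and $\sT^\circ(\cC)\ge-C$ by Lemma~\ref{lem:square}(i). So~\eqref{eq:truncated} holds if $|\sigma(\cC)|\ge1/2$. If $|\sigma(\cC)|<1/2$, both parts of $K_{3,3}$ contain a value at least $1/6$. Some value is below $1/M$, so $\sE'(\cC)\ge1/144$, and~\eqref{eq:truncated} holds again.

We insert~\eqref{eq:truncated} in~\eqref{eq:sigma1}. Every transition lies in $O(n^2)$ cells, and in at least $cn^2$ if it has a good endpoint. By (U2), Lemma~\ref{lem:sign} applies with $K=cn^2$ to the cells which contain a good graph. For the other cells we use $\sigma(\cC)^2\le3\sE(\cC)$ and~\eqref{eq:bad}. The result is
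\[
\Sigma_1\ge(c-CM\alpha)\cE(f)-C\cE_{M/6}-C\cH(f)/n^2-CM\cR .
\]

Next consider $\Sigma_2$, and let $b$ be $M$-steep. If $T_{ab}<0$, then $U_a<0$ and $|U_a|\le f(G)\le U_b$. Hence $T_{ab}\ge-3U_b^2$ for every $a$. Also $W_b\ge M^{s-1}U_b/s\ge\sqrt M\,U_b/2$, so $T_{ab}\ge\sqrt M\,U_b^2/40$ whenever $U_a\ge U_b/20$. A supported $b$ overlaps at least $cn^2$ such switches $a$. Therefore
\[
\Sigma_2\ge c\sqrt M\,\cE_M^*-C\cE_M .
\]

Let $j$ be a large integer. By the pigeonhole principle, some $M\in\{6^{j+1},\dots,6^{2j}\}$, depending on $f$, satisfies $\cE_{M/6}\le\cE_M+\cE(f)/j$. For this $M$, the bounds on $\Sigma_1$ and $\Sigma_2$ combine with~\eqref{eq:commuting} and Lemma~\ref{lem:steep} to give
\[
-\frac d{dt}\cE(f)\ge\Bigl(c-\frac Cj-CM\alpha\Bigr)\cE(f)+(c\sqrt M-C)\cE_M^*+\Bigl(\frac34\kappa-C\Bigr)\frac{\cH(f)}n-CM\cR .
\]
Choose $j$ large, then $\alpha$ small, and $\kappa$ large. The right side is then at least $c\,\cE(f)-C\cR$. Finally, H\"older's inequality gives
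\[
\E(f^2\one_{\mathcal B})=\nu_t(\rho_t^{r-1}\one_{\mathcal B})\le(\E\rho_t^2)^{\kappa/n}\,\nu_t(\mathcal B)^{2-r}.
\]
By Lemma~\ref{lem:burn}, this is at most $e^{-cn}$ once $t$ exceeds a suitable constant $t_1$.
\end{proof}

\section{Mixing times in continuous time}\label{sec:mixing}

We now convert energy decay into a mixing bound. For the proof of cutoff we need the bound to improve when the initial density is not too large.

\begin{theorem}\label{thm:warm}
In both regimes $\gamma\ge c$. Moreover, if $h\ge\log m$ and $\nu_0(\rho_0>e^h)\le\eta\le1/2$, then
\[
\|\nu_t-\pi\|_{\mathrm{TV}}\le\eta+1/\log m\qquad\text{for all }t\ge C\log h .
\]
In particular, taking $h=m\log(2m)$ gives $\tv(C\log m)\le1/\log m$.
\end{theorem}

\begin{proof}
Conditioning $\nu_0$ on $\{\rho_0\le e^h\}$ changes it by at most $\eta$ in total variation. After doubling $h$, we may thus assume that $\rho_0\le e^h$. Take $r$ from Theorem~\ref{thm:sparse} or Theorem~\ref{thm:dense}, with $t_1=1$ in the sparse regime. In either case
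\begin{equation}\label{eq:decay}
\cE(f_t)\le e^{-c(t-u)}\cE(f_u)+e^{-c\sqrt m}\qquad(t\ge u\ge t_1).
\end{equation}

We claim that $\cE(f_u)\le h^C$ for some $u\in[t_1,C\log h]$. Suppose first that $(r-1)h\le1$. The inequality $(y-z)(y^{r-1}-z^{r-1})\ge\frac{4(r-1)}{r^2}(y^{r/2}-z^{r/2})^2$, which follows from Cauchy--Schwarz, gives
\[
-\frac d{dt}\E\rho_t^r\ge3(r-1)\cE(f_t).
\]
Since $1\le\E\rho_t^r\le e^{(r-1)h}\le1+2(r-1)h$, we get $\int_0^\infty\cE(f_t)\,dt\le h$, and the claim follows. Suppose instead that $(r-1)h>1$, so that $m\le h^3$. Take $u=C\log m$. Then
\[
\cE(f_u)\le m\,\E\rho_u^r\le m\,(\E\rho_u^2)^{r-1}\le m^C .
\]
The last step uses $\E\rho_u^2\le|\Omega|\le(2m)^m$ in the sparse regime, and Lemma~\ref{lem:burn}(i) in the dense regime. This proves the claim.

Let $\bar f=\E f_t\le(\E f_t^s)^{1/s}=1$. Then $|f_t^s-\bar f^{\,s}|\le2|f_t-\bar f|(1+|f_t-\bar f|)$ and $\|\nu_t-\pi\|_{\mathrm{TV}}\le\E|f_t^s-\bar f^{\,s}|$. Since total variation distance is at most $1$, it follows that $\|\nu_t-\pi\|_{\mathrm{TV}}^2\le16\Var_\pi(f_t)$. The claim and~\eqref{eq:decay} now give
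\begin{equation}\label{eq:tv}
\|\nu_t-\pi\|_{\mathrm{TV}}^2\le16\gamma^{-1}\bigl(h^Ce^{-ct}+e^{-c\sqrt m}\bigr)\qquad(t\ge C\log h).
\end{equation}

It remains to show that $\gamma\ge c$. In the sparse regime, apply Theorem~\ref{thm:sparse} to $\rho_t=1+\beta e^{-\gamma t}\phi$, where $\bL\phi=-\gamma\phi$, and let $\beta\to0$. This gives $2\gamma\ge c$.

In the dense regime we use the theorem of Cooper, Dyer, and Greenhill~\cite{CDG} that $\tmix(\bS)$ is bounded by a fixed polynomial in $n$ for all regular sequences with $d\ge3$. It implies $\gamma\ge n^{-C}$. Taking $h=m\log(2m)$ in~\eqref{eq:tv}, we obtain $\tv(C\log n)\le1/n$. The inequality $e^{-\gamma t}\le2\tv(t)$ then gives $\gamma\ge c$.
\end{proof}

\section{Curvature and cutoff}\label{sec:cutoff}

This section proves the remaining statements in continuous time.

\begin{theorem}\label{thm:continuous}
Fix $\varepsilon,\varepsilon'\in(0,1)$ and let $m\to\infty$.
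\begin{enumerate}
\item[(i)] In both regimes, $\gamma\le4$ and $t_{\bL}(\varepsilon)\ge c\log m$.
\item[(ii)] If $\delta\to0$, or in the dense regime, $t_{\bL}(\varepsilon')-t_{\bL}(\varepsilon)=o(\log m)$.
\item[(iii)] In the sparse regime, $t_{\bL}(\varepsilon)=\log m+O(\log\Delta+\log\log m)$.
\end{enumerate}
\end{theorem}

The main input is a lower bound on the Bakry--\'Emery curvature. Let $\Gamma_2g=\frac12\bL\Gamma g-\Gamma(g,\bL g)$, where $\Gamma(\cdot,\cdot)$ is the bilinear form associated with $\Gamma$. As in~\cite{KKRT}, we estimate $\Gamma_2$ by grouping walks of length two according to their endpoints.

\begin{lemma}\label{lem:curvature}
For every degree sequence, $\Gamma_2g\ge-C\delta\,\Gamma g$. In the dense regime, for fixed small $\alpha$, we have $\Gamma_2g\ge-C\alpha\,\Gamma g$ at every $\alpha$-uniform $G$.
\end{lemma}

\begin{proof}
Fix $G$ and now write $U_a=\nabla_ag(G)$. Expanding the definition gives
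\begin{align*}
\frac4{q^2}\Gamma_2g(G)={}&\sum_{a\in\cA(G)}\sum_{b\in\cA(G^a)}\bigl(g(G^{ab})-g(G)-2U_a\bigr)^2-\sum_{a,b\in\cA(G)}(U_a-U_b)^2\\
&-\sum_{a\in\cA(G)}\bigl(|\cA(G^a)|-|\cA(G)|\bigr)U_a^2 .
\end{align*}
In the first sum, a group of $k$ walks with a common endpoint contributes at least $\frac2k\sum(U_a-U_{a'})^2$, where $a$ and $a'$ range over their first steps. The two walks given by a pair of switches which do not overlap therefore cancel the terms of that pair in the second sum.

Now consider a hexagon on $V$ whose sides alternate between edges and non-edges of $G$. Each of its three long diagonals cuts it into two $4$-cycles. One of these is a switch, and the other becomes a switch once the first is performed. This gives a group of three walks with a common endpoint. These groups are disjoint from each other and from the earlier ones. Let $\hex(a,b)$ count the hexagons which have both $a$ and $b$ as first steps, and put
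\[
Q=\sum_{a,b\text{ overlapping}}\bigl(\tfrac23\hex(a,b)-1\bigr)(U_a-U_b)^2 .
\]
We have shown that
\begin{equation}\label{eq:gamma2}
\frac4{q^2}\Gamma_2g(G)\ge Q-\sum_a\bigl(|\cA(G^a)|-|\cA(G)|\bigr)U_a^2 .
\end{equation}
Only switches which overlap $a$ contribute to $|\cA(G^a)|-|\cA(G)|$. This difference is thus $O(\Delta^2)$ by Lemma~\ref{lem:count}(ii). At an $\alpha$-uniform graph it is $O(\alpha n^2)$, by~\eqref{eq:quasi}.

Suppose that $a=uvzw$ and $b=uvz'w'$ span six vertices, and let $e=uv$. The hexagons $uvzwz'w'$ and $uvz'w'zw$ show that
\begin{equation}\label{eq:hex}
\hex(a,b)\ge\chi_e(z',w)+\chi_e(z,w').
\end{equation}
In particular clean pairs contribute nonnegatively to $Q$. By Lemma~\ref{lem:count}(ii), $Q\ge-C\Delta^2\sum_aU_a^2$, and the first assertion follows.

Now let $G$ be $\alpha$-uniform. We must prove that $Q\ge-C\alpha n^2\sum_aU_a^2$, and we ignore errors of this size from here on. For a pair $e$, let $Q_e$ be the sum of $(U_a-U_b)^2$ over switches $a,b$ through $e$. Let $Q_e'$ be the part of this sum in which $z=z'$ or $w=w'$.

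In the sum of $\chi_e(z,w')(U_a-U_b)^2$ over switches through $e$, we may replace $\chi_e(z,w')$ by $\theta_e$. For the terms $U_aU_b$ this follows from~\eqref{eq:quasi}, and for the terms $U_a^2$ and $U_b^2$ it follows from (U1). Next, if $a=uvzw$ and $b=uvzw'$ with $w\ne w'$, then every further vertex $y$ adjacent to exactly one of $w,w'$ makes one of $wuvzw'y$ and $w'uvzwy$ alternating. So $\hex(a,b)\ge2p(1-p)n-O(\alpha n)$ for such a pair, and symmetrically when $w=w'$ and $z\ne z'$. Each such pair appears in $Q_e'$ for exactly one edge $e$ and one non-edge $e$. Since each switch shares three or more vertices with only $O(n)$ others, these facts and~\eqref{eq:hex} bound $Q$ from below by
\begin{equation}\label{eq:Qe}
\sum_e\Bigl(\bigl(\tfrac43\theta_e-1\bigr)Q_e+\omega_enQ_e'\Bigr).
\end{equation}
Here we take $\omega_e=p/3$ for edges and $\omega_e=p-\frac43p^2$ for non-edges. These two values are positive and have the required sum $\frac43p(1-p)$.

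By~\eqref{eq:index}, the switches through $e$ are the edges of a bipartite graph, with $z$ on one side and $w$ on the other. Its degrees are $k+O(\alpha n)$, where $k=\theta_e(1-\theta_e)n$, and its second adjacency eigenvalue is $O(\alpha n)$. Let $\mathbf N$ be its vertex-edge incidence matrix. Then $\mathbf N\mathbf N^{\top}$ has second eigenvalue at most $k+O(\alpha n)$, and
\[
Q_e'=2\sum_{a=uvzw}(\deg z+\deg w)U_a^2-2\|\mathbf NU\|^2 .
\]
So the nonnegative form $Q_e'$, which vanishes on constants, has second smallest eigenvalue at least $2k-O(\alpha n)$. The form $Q_e$ also vanishes on constants, and its other eigenvalues equal $2N_e=2\theta_ekn+O(\alpha n^2)$. Hence $nQ_e'\ge(\theta_e^{-1}-O(\alpha))Q_e$. The resulting coefficient of $Q_e$ in~\eqref{eq:Qe} is
\[
\frac43\theta_e-1+\frac{\omega_e}{\theta_e}=
\begin{cases}\dfrac{(1-2p)^2}{3(1-p)}&\text{if $e$ is an edge,}\\[2mm]0&\text{otherwise.}\end{cases}
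\]
It is nonnegative in both cases, which proves the second assertion.
\end{proof}

Curvature gives a variance bound along the chain in the usual way.

\begin{lemma}\label{lem:local}
Start the chain from a single realization, and let $1\le t\le\log^2m$. Then
\[
\Var_{\nu_t}(g)\le2te^{C\delta t}\,\nu_t(\Gamma g).
\]
In the dense regime, for fixed small $\alpha$, we also have
\[
\Var_{\nu_t}(g)\le C_\alpha te^{C\alpha t}\bigl(\nu_t(\Gamma g)+e^{-c_\alpha n}\|g\|_\infty^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\psi(u)=\nu_u(\Gamma P_{t-u}g)$. Then $\Var_{\nu_t}(g)=2\int_0^t\psi(u)\,du$ and $\psi'(u)=2\nu_u(\Gamma_2P_{t-u}g)$. Lemma~\ref{lem:curvature} gives $\psi'\ge-C\delta\psi$ at all times. In the dense regime, Lemmas~\ref{lem:curvature} and~\ref{lem:burn}(ii) also give $\psi'\ge-C\alpha\psi-Cm\,e^{-c_\alpha n}\|g\|_\infty^2$ for $u\ge C_\alpha$. Integrating backwards from $t$ proves both bounds.
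\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}(i)]
Every pair satisfies $\E x_e\le\min(\delta,2/3)$. In the dense regime this holds because $\E x_e=d/(n-1)$. In the sparse regime it follows by double counting the transitions which change $x_e$, using Lemma~\ref{lem:count}(i). Hence
\[
\sum_e\Var_\pi(x_e)\ge\frac m{1+3\delta}\ge\frac m4,\qquad\sum_e\cE(x_e)=2q\,\E|\cA(G)|\le m .
\]
It follows that $\gamma\le4$. By the spectral theorem and Jensen's inequality, it also follows that $\sum_e\operatorname{Cov}_\pi(x_e,P_tx_e)\ge\frac m4e^{-(1+3\delta)t}$.

Start the chain from $G_0$, let $Z(G)=|G\cap G_0|$, and put $D=\nu_t(Z)-\E Z$. The average of $D$ over $G_0$ is the sum of covariances above. So we may choose $G_0$ with $D\ge\frac m4e^{-(1+3\delta)t}$. We have $\E Z\le\Delta^2$, and Lemma~\ref{lem:count}(i) gives $\Gamma Z\le C(Z+\Delta^2)$. By Lemma~\ref{lem:local} and the bound $\gamma\ge c$, the variance of $Z$ under either $\nu_t$ or $\pi$ is at most $Cte^{C\delta t}(D+\Delta^2)$. Chebyshev's inequality now gives $1-\tv(t)\le Cte^{C\delta t}\Delta/D$, this bound being trivial when $D<\Delta$. Thus
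\begin{equation}\label{eq:lower}
1-\tv(t)\le Ct\,\frac\Delta m\,e^{(1+C\delta)t}\qquad(1\le t\le\log^2m).
\end{equation}
Since $\Delta\le\sqrt m$ and $\delta\le1$, the right side tends to zero at $t=c\log m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}(ii)]
We use a truncated form of the argument in~\cite{PS}. Let $t=t_{\bL}(\varepsilon)$, which has order $\log m$, and start from any realization $G_0$. Let $K$ be the prefactor at time $t+1$ in the first bound of Lemma~\ref{lem:local} if $\delta\to0$, and in the second bound in the dense regime. Put $h=K\log^2m$ and $\ell(y)=\min(h,\max(0,\log y))$.

The function $\Theta(y)=\int_0^y\ell$ satisfies $0\le\E\Theta(\rho_u)\le h$. Hence there is a time $u\in[t,t+1]$ at which $g=\ell(\rho_u)$ satisfies
\begin{equation}\label{eq:production}
\frac q2\,\E\sum_a\nabla_a\rho_u\,\nabla_ag=-\frac d{du}\E\Theta(\rho_u)\le h .
\end{equation}

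We next bound the increments of $g$. By~\eqref{eq:tau}, $P_u=\sum_jw_j\bS^j$, where the $w_j$ are the Poisson probabilities with mean $\tau u$. For a transition $\{G,G'\}$ we have $\bS^j(G_0,G)\le3m^2\,\bS^{j+1}(G_0,G')$. Also $w_j\le m^3w_{j+1}$ for $j<m^3$, and $\sum_{j\ge m^3}w_j\le1/|\Omega|$. Hence $\rho_u(G)\le3m^5\rho_u(G')+1$, and so $|\nabla_ag|\le C\log m$.

If $\rho_u(G)\ge\rho_u(G')$ and $y=g(G)-g(G')$, then
\[
\rho_u(G)-\rho_u(G')\ge\rho_u(G)(1-e^{-y})\ge\rho_u(G)\frac y{1+y}.
\]
Together with~\eqref{eq:production}, this gives $\nu_u(\Gamma g)\le Ch\log m$. By Lemma~\ref{lem:local},
\[
\Var_{\nu_u}(g)\le CKh\log m=Ch^2/\log m .
\]

Put $\eta=1-\varepsilon$. As $u\ge t$, we have $\eta\le\E\min(\rho_u,1)\le\nu_u(\rho_u\le2/\eta)+\eta/2$. Thus $g\le\log(2/\eta)$ with $\nu_u$-probability at least $\eta/2$. On the other hand $g=h$ wherever $\rho_u>e^h$. The variance bound therefore forces $\nu_u(\rho_u>e^h)\le C/(\eta\log m)$. Applying Theorem~\ref{thm:warm} from time $u$, we obtain $\tv(t+1+C\log h)\to0$.

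If $\delta\to0$, then $\log h=o(\log m)$. In the dense regime $\log h\le C\alpha\log m+o(\log m)$, and $\alpha$ is arbitrarily small. In both cases $t_{\bL}(\varepsilon')\le t_{\bL}(\varepsilon)+o(\log m)$, and the roles of $\varepsilon$ and $\varepsilon'$ can be exchanged.
\end{proof}

For part (iii) we use a theorem of Diaconis and Holmes~\cite[Thm.~1]{DH}. Consider the walk on pairings of $2m$ points which moves to a uniform one of the $m(m-1)$ pairings that differ from the current one in exactly two pairs. Their theorem implies that its total variation distance from uniform after $\frac12m(\log m+x)$ steps tends to zero as $x\to\infty$, uniformly in large $m$.

\begin{proof}[Proof of Theorem~\ref{thm:continuous}(iii)]
Considering separately $\Delta\le m^{1/4}$ and $\Delta>m^{1/4}$ shows that $\delta\log m\le1+4\log\Delta$. The lower bound therefore follows from~\eqref{eq:lower}.

For the upper bound, give each vertex $v$ a set of $d_v$ half-edges. Call a pairing of the $2m$ half-edges \emph{valid} if it yields a simple graph. Every realization comes from the same number of valid pairings. Let each transposition $\vartheta$ of half-edges ring at rate $q/2$. When it rings, replace the current valid pairing $X$ by $\vartheta X$ if this is valid, and reject the move otherwise. Each switch is produced by two transpositions, so $X_t$ projects to the chain generated by $\bL$. By the count in Lemma~\ref{lem:count}, only $O(m\Delta^2)$ transpositions would be rejected at any time. Rejections thus occur at rate $O(\Delta^2)$.

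Let $\varphi_t$ be a permutation which starts at the identity and is replaced by $\varphi\vartheta$ whenever $\vartheta$ is rejected. At every ring, $\widetilde X=\varphi X$ is replaced by $(\varphi\vartheta\varphi^{-1})\widetilde X$. Conjugation permutes the transpositions, so $\widetilde X_t$ is the walk of Diaconis and Holmes, run at rate $qm(m-1)=(m-1)/2$.

Take $t=\log m+\log\log m$ and $k=\lceil\Delta^2\log^2m\rceil$. Then $\widetilde X_t$ is within $o(1)$ of uniform, and with probability $1-o(1)$ it differs from $X_t$ by at most $k$ transpositions. Let $h=3k\log(2m)$. Since $\pi(\rho_t>e^h)\le e^{-h}$, at most a fraction $e^{-h}$ of all pairings project into $\{\rho_t>e^h\}$. At most a fraction $(2m)^{2k}e^{-h}=o(1)$ of all pairings lie within $k$ transpositions of these. Hence $\nu_t(\rho_t>e^h)=o(1)$, uniformly in the initial state. Theorem~\ref{thm:warm} gives $\tv(t+C\log h)\to0$, and $\log h=O(\log\Delta+\log\log m)$.
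\end{proof}

\section{Comparing continuous and discrete time}\label{sec:discrete}

It remains to transfer the results to $\bS$. We allow a general time scale $\tau$, so that we can also pass to complements.

\begin{proposition}\label{prop:discrete}
In either regime, suppose that $\tau\ge m$ and that the kernel $\bS=\bI+\bL/\tau$ has all diagonal entries at least $1/2$. For fixed $0<\varepsilon<\varepsilon'<1$ and large $m$,
\[
\tau\bigl(t_{\bL}(\varepsilon')-1\bigr)\le\tmix(\bS,\varepsilon)\le\tau\bigl(t_{\bL}(c\varepsilon)+C_\varepsilon\bigr).
\]
\end{proposition}

\begin{proof}
Write $\bS=(\bI+\mathbf K)/2$, where $\mathbf K$ is a Markov kernel. Both $\bS^k$ and $P_{k/\tau}$ are mixtures of the powers $\mathbf K^j$, with weights given by $\mathrm{Bin}(k,1/2)$ and $\mathrm{Poi}(k/2)$ respectively. The ratio of these weights is
\[
\frac{\Prob(\mathrm{Poi}(k/2)=k-j)}{\Prob(\mathrm{Poi}(k)=k)}\le C,
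\]
by Stirling's formula. Hence $\bS^k(G,\cdot)\le CP_{k/\tau}(G,\cdot)$. So $\bS^k(G,\cdot)$ is the sum of a measure bounded by $C\pi$ and a measure of mass at most $C\tv(k/\tau)$. The kernel $\bS$ has nonnegative eigenvalues and gap $\gamma/\tau\ge c/\tau$. After $j$ more steps, the first measure is therefore within $Ce^{-cj/\tau}$ of a multiple of $\pi$. This proves the upper bound.

Now let $k=\tmix(\bS,\varepsilon)$, which is $O(\tau\log m)$ by the upper bound and Theorem~\ref{thm:warm}. The kernel $P_{k/\tau+1}$ performs a Poisson number of steps of $\bS$, with mean $k+\tau$. This number is less than $k$ with probability at most $(k+\tau)/\tau^2=o(1)$. Hence $\tv(k/\tau+1)\le\varepsilon'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}--\ref{thm:location}]
There are finitely many degree sequences with any given $m$, so we may assume that $m$ is large. Theorems~\ref{thm:main} and~\ref{thm:location} follow from~\eqref{eq:tau}, Theorems~\ref{thm:warm} and~\ref{thm:continuous}, and Proposition~\ref{prop:discrete}.

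A regular sequence with $d\le n/2$ has $\delta=2d/n$. It thus lies in the sparse regime, or in the dense regime with $p_0=\delta_0/2$. The same results show that $\tmix(\bS)$ has order $dn\log n$. If $d>n/2$, complementation maps realizations and switches to those of degree $d'=n-1-d$, where $1\le d'\le n/2$. Under this map $\bS$ becomes $\bI+\bL'/\tau$, where $\bL'$ is the generator for degree $d'$ and $\tau=6N/(d'n)$ has order $n^3/(n-d)$. Proposition~\ref{prop:discrete} completes the proof of Theorem~\ref{thm:regular}.

When $\Delta^2=o(m)$, Theorem~\ref{thm:cutoff} follows from Theorem~\ref{thm:continuous}(i)--(ii) and Proposition~\ref{prop:discrete}. For regular sequences we take complements as above, so that the generator has degree $d\le n/2$. Every subsequence then has a further subsequence along which $d/n$ converges. If the limit is zero, then $\delta\to0$. If it is positive, we are in the dense regime for a suitable $p_0$. Theorem~\ref{thm:continuous} and Proposition~\ref{prop:discrete} give cutoff in both cases, and hence along the whole sequence.
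\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, and G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem{Cap} P. Caputo, \emph{On the spectral gap of the Kac walk and other binary collision processes}, ALEA 4 (2008).

\bibitem{CDP} P. Caputo, P. Dai Pra, and G. Posta, \emph{Convex entropy decay via the Bochner--Bakry--Emery approach}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009).

\bibitem{CDG} C. Cooper, M. Dyer, and C. Greenhill, \emph{Sampling regular graphs and a peer-to-peer network}, Combin. Probab. Comput. 16 (2007). Corrigendum, arXiv:1203.6111.

\bibitem{DH} P. Diaconis and S. Holmes, \emph{Random walks on trees and matchings}, Electron. J. Probab. 7 (2002), no. 6.

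\bibitem{Ric} \emph{Entropic Ricci curvature of the symmetric group}, preprint, arXiv:2612.25400.

\bibitem{EMT} M. Erbar, J. Maas, and P. Tetali, \emph{Discrete Ricci curvature bounds for Bernoulli--Laplace and random transposition models}, Ann. Fac. Sci. Toulouse Math. 24 (2015).

\bibitem{EGM} P. L. Erd\H os, C. Greenhill, T. R. Mezei, I. Mikl\'os, D. Solt\'esz, and L. Soukup, \emph{The mixing time of switch Markov chains: a unified approach}, European J. Combin. 99 (2022).

\bibitem{FQW} W. Fu, Q. Qin, and G. Wang, \emph{Spectral gap for the binary fixed-margin swap chain}, arXiv:2606.22636.

\bibitem{GS} C. Greenhill and M. Sfragara, \emph{The switch Markov chain for sampling irregular graphs and digraphs}, Theoret. Comput. Sci. 719 (2018).

\bibitem{JY} A. J\"ungel and W. Yue, \emph{Discrete Beckner inequalities via the Bochner--Bakry--Emery approach for Markov chains}, Ann. Appl. Probab. 27 (2017).

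\bibitem{KTV} R. Kannan, P. Tetali, and S. Vempala, \emph{Simple Markov-chain algorithms for generating bipartite graphs and tournaments}, Random Structures Algorithms 14 (1999).

\bibitem{KKRT} B. Klartag, G. Kozma, P. Ralli, and P. Tetali, \emph{Discrete curvature and abelian groups}, Canad. J. Math. 68 (2016).

\bibitem{KBM} A. Kortchemski, A. Bu\v si\'c, and L. Massouli\'e, \emph{Macroscopic cutoff for a constrained switch chain}, arXiv:2612.19353.

\bibitem{LP} D. A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., Amer. Math. Soc., 2017.

\bibitem{LY} S. L. Lu and H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics}, Comm. Math. Phys. 156 (1993).

\bibitem{OT} S. Olesker-Taylor, \emph{Cutoff for rewiring dynamics on perfect matchings}, arXiv:2108.11890.

\bibitem{OAI} OpenAI, \emph{Polynomial mixing of the switch chain for every graphical degree sequence}, preprint, September 2026, github.com/openai/math.

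\bibitem{PS} F. Pedrotti and J. Salez, \emph{A new cutoff criterion for non-negatively curved chains}, arXiv:2501.13079.

\bibitem{Rob} S. J. Robertson, \emph{Mixing times of switch chains via high-dimensional expansion}, arXiv:2610.09506.

\bibitem{Sal} J. Salez, \emph{Cutoff for non-negatively curved Markov chains}, J. Eur. Math. Soc. 26 (2024).

\bibitem{TY1} K. Tikhomirov and P. Youssef, \emph{Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs}, Probab. Theory Related Fields 185 (2023).

\bibitem{TY2} K. Tikhomirov and P. Youssef, \emph{Regularized modified log-Sobolev inequalities and comparison of Markov chains}, Ann. Probab. 52 (2024).

\end{thebibliography}

\end{document}
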